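\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theoreme}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Fil}{Fil}

\title[Moduli of supersingular curves]{Moduli of supersingular curves in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the supersingular locus in the moduli space of smooth curves of genus $g$ has dimension $O((\log g)^2)$ once the characteristic is large in terms of $g$. The same bound holds for any family whose Jacobian is constant up to isogeny. For a set of primes of positive density, we also show that the curves with first Newton slope $\lambda>0$ have $O(\log g\,(\log g+1/\lambda))$ moduli. Both results come from a bound for the dimension of a family of complex curves in terms of its monodromy.
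\end{abstract}

\maketitle

\section*{Introduction}

Faber and van der Geer \cite{FG} proved that the curves of genus $g\geq2$ and $p$-rank zero form a locus of dimension $2g-3$ in $\mathcal M_g\otimes\F_p$. These are the curves whose Newton polygon has a positive first slope. Little is known about the dimension when a larger first slope is required. The extreme case is that of supersingular curves, whose slopes all equal $1/2$. A dimension count in $\mathcal A_g$ suggests that they are very rare, but they exist in arbitrarily large genus, and in characteristic two they move in families of unbounded dimension \cite{GV}. The upper bounds we know of for the dimension of the supersingular locus are linear in $g$; see \cite{AP,Pr}.

For Artin--Schreier curves, Blache \cite{Bl} gives an analogue of Manin's congruence \cite{Ma} along the first slope, which turns a jump of this slope into equations on the coefficients of the curve. Behind this lies a question that makes sense for all curves: how many moduli can a curve have when its first slope is large? We study it in large characteristic.

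Let $C$ be a smooth projective curve over an algebraically closed field of characteristic $p$. Its \emph{number of moduli} $m(C)$ is the dimension of the closure of its point in $\mathcal M_g\otimes\F_p$. Logarithms are in base $2$, and $c$ denotes an absolute constant.

\begin{theoreme}\label{T1}
Let $g\geq2$. For all but finitely many primes $p$, every curve $C$ of genus $g$ in characteristic $p$ whose Jacobian is isogenous to an abelian variety defined over $\overline\F_p$ satisfies
$$m(C)\leq c\,(\log g)^2 .$$
In particular the supersingular locus of $\mathcal M_g\otimes\F_p$ has dimension at most $c\,(\log g)^2$.
\end{theoreme}

\begin{theoreme}\label{T2}
Let $g\geq2$. There is a number field $E_g$ such that, for all but finitely many primes $p$ that split completely in $E_g$, every curve $C$ of genus $g$ in characteristic $p$ with first slope $\lambda>0$ satisfies
$$m(C)\leq c\,\log g\,\bigl(\log g+1/\lambda\bigr).$$
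\end{theoreme}

These bounds hold on every component of the loci in question, including those that parametrize curves with extra automorphisms or endomorphisms. The constant $c$ is explicit but large, so the results are of interest for large $g$. The proof gives no bound for the exceptional primes, and it says nothing about isolated supersingular curves.

Curves of $p$-rank zero have $\lambda\geq1/g$, so Theorem \ref{T2} is sharp for them up to the factor $\log g$. It also needs some restriction on $p$: in characteristic two, the hyperelliptic curves of $2$-rank zero have $g-1$ moduli and first slope at least $1/\log(2g+2)$ \cite{SZ}.

\medskip

Urbanik and Yang \cite{UY1,UY2} showed that the Ax--Schanuel theorem for complex period maps constrains special loci in large characteristic, supersingular loci among them. We use this principle. By itself it gives no bound for the dimension, because a large family could lie in the reduction of a subvariety of $\mathcal M_g$ with small monodromy. Our main work is to control all such subvarieties.

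For an irreducible subvariety $Y$ of $\mathcal M_g\otimes\C$, write the Lie algebra of its algebraic monodromy group as a sum of $\Q$-simple ideals $\fg_a$. Let $n_a$ be the complex dimension of the hermitian symmetric domain of $\fg_a$.

\begin{theoreme}\label{T3}
We have $\dim Y\leq\sum_a\lceil n_a/2\rceil+c\,(\log g)^2$.
\end{theoreme}

The case where $Y$ is totally geodesic in $\mathcal A_g$, that is $\dim Y=\sum n_a$, is the subject of the Coleman--Oort conjecture. We borrow several tools from work on it: the Johnson homomorphism \cite{Ha}, adjoint forms of flat differentials \cite{PT,GPT}, and slope inequalities \cite{LZ}.

\medskip

Section \ref{S1} collects what we need about monodromy. In Section \ref{S2} we use the mixed Ax--Schanuel theorem to show that a family with many moduli has a partly trivial Ceresa normal function. This produces a tower of quotient curves, whose length is at most logarithmic in $g$, and Theorem \ref{T3} follows. In Section \ref{S3} we show that conditions on Frobenius place the Hodge filtration in a small Schubert variety, and we prove Theorems \ref{T1} and \ref{T2}.

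\section{Monodromy and the Ax--Schanuel theorem}\label{S1}

This section fixes notation and recalls known results. By a \emph{family} we mean a smooth projective family $\mathcal C\to Y$ of curves of genus $g\geq2$ over a smooth connected quasi-projective complex variety, with generically finite moduli map. We may replace $Y$ by a generically finite cover. So we assume that the family has a section, that the moduli map is quasi-finite, and that the algebraic monodromy group $G$ is connected.

Fix a very general point $y\in Y$ and set $H=H^1(C_y,\C)$. For $t$ near $y$, we regard $F_t=H^0(C_t,\Omega^1)$ as a subspace of $H$ by parallel transport.

\subsection{The monodromy algebra}

The group $G$ is semisimple and normal in the Mumford--Tate group at $y$ \cite{An}. Write its Lie algebra as a sum $\fg=\bigoplus_{a\in A}\fg_a$ of $\Q$-simple ideals, and $\fg_a\otimes\C=\bigoplus_{v|a}\fg_v$ as a sum of simple ideals. The $\fg_v$ with $v|a$ are isomorphic; let $\ell_a$ be their rank. Each $\fg_v$ is stable under complex conjugation and has a Hodge decomposition of type $(1,-1),(0,0),(-1,1)$, given by the eigenvalues $1,0,-1$ of an element $h_v\in\fg_v$. We call $v$ \emph{active} if $h_v\neq0$. Since the monodromy is discrete, each $a$ has an active $v|a$.

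The period map $t\mapsto F_t$ takes its values in the flag variety
$$D=G(\C)\cdot F_y=\prod_{v\text{ active}}D_v .$$
For $I\subset A$, let $D_I$ be the product of the $D_v$ with $v|a$, $a\in I$. Set $n_v=\dim D_v$ and $n_a=\dim D_a$.

The Hodge grading of $H$ has only two weights. It follows that
$$H=H_0\oplus\bigoplus_{v\text{ active}}H_v,\qquad H_v=\fg_vH,$$
where an active $\fg_v$ acts trivially on all summands but $H_v$. Let $H_a$ be the sum of the $H_v$ with $v|a$ active. Every $F\in D$ is compatible with this decomposition, and $F\cap H_0$ does not depend on $F$.

A \emph{constituent} at $v$ is an irreducible $\fg_v$-submodule $M$ of $H_v$. Its conjugate $\overline M$ is a constituent isomorphic to $M^*$. The element $h_v$ has two eigenvalues on $M$, and $F_y\cap M$ is the eigenspace of the positive one. The space $F\cap M$ depends only on the component of $F$ in $D_v$, and determines it. The sum of these spaces is $F\cap H_v$.

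Call a vector of $M$ \emph{extremal} if it is a highest weight vector for some Borel subalgebra. The space $F_y\cap M$ is spanned by extremal vectors. For extremal $\gamma$, let $\kappa(M)$ be the codimension of the irreducible variety $\{F\in D_v:\gamma\in F\}$. Satake's classification (\cite{Sa}, \cite[1.3]{De1}) leaves the following cases.
$$\begin{array}{c|c|c|c|c|c}
&\fg_v&D_v&n_v&M&\{\kappa(M),\kappa(\overline M)\}\\ \hline
1&\mathfrak{sl}_r&\mathrm{Gr}(s,r),\ 2\leq s\leq r-2&s(r-s)&\C^r\text{ or its dual}&\{s,r-s\}\\
2&\mathfrak{sp}_{2\ell},\ \ell\geq2&\mathrm{LG}(\ell,2\ell)&\ell(\ell+1)/2&\C^{2\ell}&\{\ell\}\\
3&\mathfrak{so}_{2\ell},\ \ell\geq5&\mathrm{OG}(\ell,2\ell)&\ell(\ell-1)/2&\C^{2\ell}&\{\ell-1\}\\
4&\mathfrak{sl}_r&\PP^{r-1}&r-1&\Lambda^k\C^r&\{k,r-k\}\\
5&\mathfrak{so}_{n+2},\ n\geq5&\text{quadric}&n&\text{(half-)spin}&\{\lceil n/2\rceil\}
\end{array}$$
In case 4 the variety $\{F:\gamma\in F\}$ consists of the lines in the subspace defined by the decomposable vector $\gamma$. In case 5 it consists of the lines in the maximal isotropic subspace defined by the pure spinor $\gamma$.

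Let $\kappa_v$ be the maximum of $\min(\kappa(M),\kappa(\overline M))$ over the constituents at $v$. For $v|a$, the table gives
\begin{equation}\label{kappa}
\kappa(M)\leq\ell_a,\qquad\kappa_v\leq\lceil n_v/2\rceil .
\end{equation}

\subsection{Subvarieties through a very general point}

Consider an admissible, graded-polarized, integral variation of mixed Hodge structure on $Y$ for which $y$ is Hodge generic. Let $S\subset Y$ be an irreducible subvariety containing $y$. Its connected algebraic monodromy group, computed on a resolution, is normal in the Mumford--Tate group at $y$, by Andr\'e's theorem \cite[Theorem 1]{An}. We use the Ax--Schanuel theorem of Chiu \cite{Ch} and Gao--Klingler \cite[Theorem 1.1]{GK} in the following form.

\begin{theorem}\label{AS}
Let $Z\subset Y$ be an irreducible analytic germ at $y$, with Zariski closure $S$. Let $\mathcal D_S$ be the orbit of the Hodge filtration at $y$ under the complex points of the connected monodromy group of $S$. If the period map sends $Z$ into an algebraic subset $\Omega$ of $\mathcal D_S$, then
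$$\dim S-\dim Z\geq\codim\Omega .$$
\end{theorem}

Return to the variation $H$. We say that $a$ \emph{moves} on a germ if the period map to $D_a$ is not constant on it. By normality, the monodromy algebra $\fg_S$ of $S$ is a sum of some of the $\fg_a$. They are those for which $a$ moves on $S$, since the period map of $S$ lands in an orbit of its monodromy group, and a discrete subgroup of a compact group is finite.

Let $\rho(I)$ be the generic rank of the period map to $D_I$. Then $\rho(A)=\dim Y$ by Torelli's theorem. The fibre of this map through $y$ is the germ of an irreducible algebraic subvariety $Y_I$, by Borel's theorem \cite{Bo}. Near $y$ it is smooth, and its period map to $D_J$ has constant rank $\rho(I\cup J)-\rho(I)$. A \emph{disc} is a holomorphic map from a small disc $\Delta$ that sends $0$ to $y$. A dimension count gives the following.

\begin{lemma}\label{disc}
Let $\Omega\subset D_J$ be a subvariety containing the image of $y$, of codimension less than $\rho(I\cup J)-\rho(I)$ at this point. Then there is a disc in $Y_I$ that maps into $\Omega$ and on which some $a\in J$ moves.
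\end{lemma}

\subsection{Balanced constituents}

We call a constituent $M$ \emph{balanced} if both $\dim(F_y\cap M)$ and $\dim M-\dim(F_y\cap M)$ are at least $\frac1{24}\dim M$.

\begin{lemma}\label{balanced}
If $\dim Y>0$, there is a balanced constituent.
\end{lemma}

\begin{proof}
Restrict the family to a curve through $y$, and take a semistable model $f:X\to B$ after a finite base change. It is not isotrivial, so the largest slope $\mu$ of a subbundle of $f_*\omega_{X/B}$ is positive. Xiao's inequality \cite[Lemma 2]{Xi} and Noether's formula give
$$(2g-2)\mu\leq\omega_{X/B}^2\leq12\deg f_*\omega_{X/B}.$$

Write $H$ as a direct sum of irreducible complex subvariations $H_i$ over $Y$. Each one lies in $H_0$ or is a sum of isomorphic constituents. The bundle $f_*\omega_{X/B}$ is the sum of their extended Hodge bundles $\mathcal F_i$. The canonical extension $\mathcal H_i$ has degree zero, so the Hodge bundle $(\mathcal H_i/\mathcal F_i)^*$ of $\overline H_i$ has the same degree as $\mathcal F_i$. Both are subbundles of $f_*\omega_{X/B}$. If no constituent is balanced, one of them has rank less than $\frac1{24}\dim H_i$, and $\deg\mathcal F_i<\frac\mu{24}\dim H_i$. Summing over $i$, we get $(2g-2)\mu<g\mu$, which is false.
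\end{proof}

\section{The Ceresa cycle and quotient curves}\label{S2}

In this section we prove a weighted form of Theorem \ref{T3}. We first give a criterion for a part of the Ceresa normal function to be trivial. We then show that enough of this triviality forces a map to a fixed curve.

\subsection{The Ceresa extension}

Embed $C_t$ in its Jacobian using the section, and let $\Gamma_t$ be a continuous family of $3$-chains with boundary $C_t-[-1]_*C_t$. We regard $\theta\in\Lambda^3H$ as a translation invariant form, and set $\nu_t(\theta)=\int_{\Gamma_t}\theta$. The Ceresa cycle defines an admissible variation of mixed Hodge structure $\widehat H$, an extension of $\Lambda^3H$ by $\Z(-1)$. In a local flat trivialization $\widehat H=\C\oplus\Lambda^3H$, we have
$$F_t^j\widehat H=\{(\nu_t(\theta),\theta):\theta\in F_t^j\Lambda^3H\},\qquad j=2,3 .$$

For an irreducible subvariety $S$ through $y$, let $\widehat G_S$ be the connected monodromy group of $\widehat H\oplus H$ on $S$. Its elements that act trivially on $H$ form a subspace $V_S$ of $(\Lambda^3H)^*$, defined over $\Q$. Let $N_S\subset\Lambda^3H$ be the annihilator of $V_S$. By Andr\'e's theorem, $N_S$ is a rational sub-Hodge structure. In particular it is stable under complex conjugation and under the whole of $G$. For $S'\subset S$, the group $V_S$ normalizes $\widehat G_{S'}$, and taking commutators gives
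\begin{equation}\label{comm}
\fg_{S'}\cdot V_S\subset V_{S'} .
\end{equation}

Assertion (ii) below rests on the excess intersection forced by Griffiths transversality in level three; compare \cite{BKU}.

\begin{lemma}\label{ceresa}
Let $S=Y_I$ for some $I\subset A$.
\begin{itemize}
\item[(i)] If $\theta\in N_S$ lies in $F^2_t$ along a disc in $S$, then $\nu_t(\theta)$ is constant on this disc.
\item[(ii)] Let $\theta\in\Lambda^3F_y$, let $Z$ be an irreducible component at $y$ of $\{t\in S:\theta\in\Lambda^3F_t\}$, and let $S'$ be its Zariski closure. Then $\theta\in N_{S'}$.
\item[(iii)] Suppose that $\gamma_1,\gamma_2,\gamma_3$ lie in $F_t$ along a disc in $S$ on which $a$ moves, and that one of them lies in $H_a$. Then $\gamma_1\wedge\gamma_2\wedge\gamma_3\in N_S$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), pass to a finite cover of the smooth locus of $S$ with connected monodromy group. On the subvariation $\C\oplus N_S$ of $\widehat H$, this group acts through its semisimple quotient. Hence there is an invariant linear form that is the identity on $\C$. By the theorem of the fixed part \cite{StZ}, the invariant forms make up a constant mixed Hodge structure. By strictness we can choose our form in $F^{-1}$, and it then kills $F_t^2$ for all $t$. This gives (i).

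For (ii), let $D'$ and $\widehat D'$ be the orbits of $\widehat G_{S'}(\C)$ through the Hodge filtrations of $H$ and of $\widehat H\oplus H$ at $y$. Let $\Omega$ be an irreducible component of $\{F\in D':\theta\in\Lambda^3F\}$ containing the image of $Z$. Then $Z$ is a component of the inverse image of $\Omega$ in $S'$. Since $D'$ is smooth,
\begin{equation}\label{typical}
\dim S'-\dim Z\leq\codim\Omega .
\end{equation}
Along $Z$, the section $(\nu_t(\theta),\theta)$ lies in $F_t^3$. Its derivative lies in $F_t^2\cap\C=0$, so it is a constant vector $\widehat\theta$.

The map $\widehat D'\to D'$ is a homogeneous fibration with connected fibres. So the inverse image $\Omega_1$ of $\Omega$ is irreducible, with the same codimension as $\Omega$. The period map sends $Z$ into the closed subset $\Omega_2\subset\Omega_1$ defined by $\widehat\theta\in F^3$. Suppose that some element of $V_{S'}$ does not vanish on $\theta$. It preserves $\Omega_1$, and it sends every point of $\Omega_2$ outside $\Omega_2$, because $F^3\cap\C=0$. Then $\codim\Omega_2>\codim\Omega$, and Theorem \ref{AS} contradicts (\ref{typical}).

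For (iii), set $\theta=\gamma_1\wedge\gamma_2\wedge\gamma_3$ and apply (ii) to a component containing the disc. We have $\fg_a\subset\fg_{S'}$, so (\ref{comm}) gives $\fg_a\theta\subset N_S$. The element $h=\sum_{v|a}h_v$ has nonnegative eigenvalues on $F_y$, and positive ones on $F_y\cap H_a$. Thus $\theta$ is a linear combination of the $h^j\theta$ with $j\geq1$, which lie in $N_S$.
\end{proof}

\subsection{Adjoint forms}

Let $U\subset F_y$ be a subspace of dimension $u\geq2$. The functions $\omega/\omega'$ and $d(\omega/\omega')/\omega''$, for nonzero forms in $U$, generate the function field of a quotient $C_U$ of $C_y$. It is the smallest quotient from which all forms in $U$ are pulled back, and its genus is at least $2$.

Consider a disc along which $U\subset F_t$, and let $\mathcal C_\Delta$ be the family over it. Integration from the section defines a multivalued holomorphic map $\phi:\mathcal C_\Delta\to U^*$, whose periods do not depend on $t$. Each $\omega\in U$ thus lifts to a closed holomorphic form $\widetilde\omega=d\langle\phi,\omega\rangle$. Writing $\widetilde\omega_1\wedge\widetilde\omega_2=dt\wedge\alpha$ defines the \emph{adjoint form} $\alpha_t(\omega_1,\omega_2)\in F_t$. For $\gamma\in H$ we have
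\begin{equation}\label{adjoint}
\frac d{dt}\nu_t(\omega_1\wedge\omega_2\wedge\gamma)=\pm2\int_{C_t}\alpha_t(\omega_1,\omega_2)\wedge\gamma .
\end{equation}
Indeed, by Stokes' formula, the variation of $\nu_t(\theta)$ along a path is twice the integral of $\theta$ over the part of $\mathcal C_\Delta$ above this path. Formula (\ref{adjoint}) goes back to Harris \cite{Hs} and Collino--Pirola \cite{CP}.

The first step of the next proof is a case of Green's $K_{p,1}$ theorem \cite{Gr}. The last step is the tubular Castelnuovo--de Franchis theorem of \cite{GST}.

\begin{lemma}\label{rigid}
Suppose that $\alpha_t(\omega_1,\omega_2)\in U$ for all $t\in\Delta$ and all $\omega_1,\omega_2\in U$. Then $C_y\to C_U$ extends to a holomorphic map $\mathcal C_\Delta\to C_U$.
\end{lemma}

\begin{proof}
Let $B_t:U^*\to\Lambda^2U^*$ be the transpose of $\alpha_t$. In local coordinates $(z,t)$,
\begin{equation}\label{Bt}
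\partial_t\phi\wedge\partial_z\phi=B_t(\partial_z\phi).
\end{equation}
Call $B_t$ trivial if $B_t(x)=b\wedge x$ for some $b\in U^*$. We claim that every $B_t$ is trivial. Otherwise $B_t$ is nontrivial on a dense open subset of $\Delta$.

Fix $t$ in this subset. Let $\Sigma_t\subset\PP(U^*)$ be the image of $C_t$ under $[\partial_z\phi]$. It is an irreducible nondegenerate curve, and $x\wedge B_t(x)=0$ on the cone over it. Take general points $e_1,\dots,e_u$ of this cone as a basis, with coordinates $x_i$, and write $B_t(e_i)=\sum_{k\neq i}b_{ik}\,e_k\wedge e_i$. For distinct $i,j,k$, the coefficient of $e_i\wedge e_j\wedge e_k$ gives
$$\frac{b_{ik}-b_{jk}}{x_k}+\frac{b_{ji}-b_{ki}}{x_i}+\frac{b_{kj}-b_{ij}}{x_j}=0\quad\text{on }\Sigma_t .$$
The $e_i$ are general and play symmetric roles, so either all these numerators vanish, for all triples, or none does. In the first case, which includes $u=2$, the map $B_t$ is trivial. So we are in the second case, and every $1/x_k$ is a combination of $1/x_1$ and $1/x_2$. Hence $\Sigma_t$ is a rational curve.

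Now take $t$ general. A general fibre of $C_t\to\Sigma_t$, over a point $[x]$, extends to local sections $P_1,\dots,P_k$ of $\mathcal C_\Delta$ that form a fibre for all nearby parameters. Any two fibres are linearly equivalent. By Abel's theorem and the constancy of the periods,
$$b=\frac1k\frac d{dt}\sum_j\phi(P_j(t))$$
does not depend on the chosen fibre. By (\ref{Bt}), $\frac d{dt}\phi(P_j(t))\wedge x=B_t(x)$ for each $j$, so $b\wedge x=B_t(x)$. These $x$ span $U^*$, so $B_t$ is trivial. This contradiction proves the claim.

Thus $B_t(x)=b(t)\wedge x$ with $b$ holomorphic. After we subtract a primitive of $b$ from $\phi$, the map $\phi$ has rank one. Near a general point of $C_y$, take one of its components as the coordinate $z$. Then $\phi$ depends only on $z$. So do the meromorphic functions $\widetilde\omega/\widetilde\omega'$ and $d(\widetilde\omega/\widetilde\omega')/\widetilde\omega''$ on $\mathcal C_\Delta$, formed with the new $\phi$. They therefore satisfy the same polynomial relations as their restrictions to $C_y$, and define a meromorphic map $\mathcal C_\Delta\to C_U$. It is holomorphic because $C_U$ has positive genus.
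\end{proof}

\subsection{Test spaces}

For each active $v$, choose a Cartan subalgebra of $\fg_v$ that contains $h_v$ and is stable under conjugation. Its real points are compact, so conjugation sends each root to its opposite. Let $X_v\in\fg_v^{1,-1}$ be a long root vector. In case 2 of the table, let $X_v$ instead be a sum of vectors for two orthogonal long roots in $\fg_v^{1,-1}$. We scale the root vectors so that $X_v,\overline X_v,[X_v,\overline X_v]$ is an $\mathfrak{sl}_2$-triple.

\begin{definition}
A \emph{test space} for $I\subset A$ is a subspace $U=XH$ of dimension at least $2$, where $X$ is the sum of the $X_v$ over some set of active $v$ dividing elements of $I$.
\end{definition}

We have $XH\subset F_y$ and $X^2=0$. The theory of $\mathfrak{sl}_2$ gives
$$H=U\oplus\overline U\oplus H^X,\qquad H^X=\ker X\cap\ker\overline X .$$
The space $H^X$ is a real sub-Hodge structure, and $U^\perp=U\oplus H^X$ for the cup product. The Weyl element $w\in G(\C)$ of this $\mathfrak{sl}_2$ exchanges $U$ and $\overline U$, and is the identity on $H^X$.

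The subspace $H^1(C_U)$ of $H$ is a rational sub-Hodge structure, so it is stable under $G$.

\begin{proposition}\label{quotient}
Let $U$ be a test space for $I$, let $S$ be $Y$ or $Y_I$, and set
$$R=\{\gamma\in H:\ \Lambda^2U\wedge\gamma\subset N_S\}.$$
Assume that
\begin{itemize}
\item[(i)] $R$ contains $F_y\cap H_0$, and $F_y\cap H_a$ for all $a\in I$;
\item[(ii)] for $v|b$ active with $b\notin I$, $R$ contains a nonzero vector of every constituent $M$ at $v$ with $\kappa(M)\leq\kappa_v$.
\end{itemize}
If $a\in A$ moves on a disc in $S$ along which $U\subset F_t$, then $\fg_a$ acts trivially on $H^1(C_U)$.
\end{proposition}

\begin{proof}
The antilinear map $\gamma\mapsto w\overline\gamma$ preserves $U$ and $N_S$, hence $R$. So $R\cap H^X$ is stable under conjugation.

For $v$ as in (ii), the algebra $\fg_v$ kills $U$, so it preserves $R$. Thus $R$ contains the constituents with $\kappa(M)\leq\kappa_v$. Since $H_v\subset H^X$, it contains their conjugates, and $H_v\subset R$. With (i), this shows that $R$ contains $F_y$. Hence it contains $U$, the space $F_y\cap H^X$, and the conjugate of the latter. So $U^\perp\subset R$.

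By Lemma \ref{ceresa}(i) and (\ref{adjoint}), the adjoint forms along the disc are orthogonal to $U^\perp$, and therefore lie in $U$. By Lemma \ref{rigid}, $F_t\cap H^1(C_U)$ is constant. If $\fg_a$ acted nontrivially on $H^1(C_U)$, it would act faithfully. This space would then contain a constituent at each active $v|a$, and $a$ would not move.
\end{proof}

\subsection{The dimension bound}

\begin{definition}
Let $0<\varepsilon\leq1$. Integers $(w_a)_{a\in A}$ are \emph{$\varepsilon$-admissible} if $w_a\geq\varepsilon n_a$, and $w_a\geq\kappa_v$ for every active $v|a$. For such integers we set
$$e(I)=\rho(I)-\sum_{a\in I}w_a .$$
A set $I\subset A$ is \emph{closed} if $e(J)>e(I)$ for all $J\supsetneq I$.
\end{definition}

We fix $\varepsilon$-admissible integers and apply Proposition \ref{quotient} twice.

\begin{lemma}\label{step}
For every $a\in A$ there is a set $J\ni a$ with $e(J)\leq3\ell_a-w_a$.
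\end{lemma}

\begin{proof}
Suppose not. Then $\rho(\{a\})>3\ell_a$, and $\rho(\{a,b\})>3\ell_a+w_b$ for all $b\neq a$.

There is a test space $U$ for $\{a\}$ such that $\{F\in D_a:U\subset F\}$ has codimension at most $2\ell_a$ at $F_y$. If $\ell_a=1$, there are two active $v|a$ because $n_a>3$, and we use both. If $\ell_a\geq2$, we use a single active $v$. The operator $X_v$ has rank at least two on $H$: this is clear except for the standard representation of $\mathfrak{sl}_r$, $r\geq3$, which occurs together with its dual. In cases 4 and 5 we have $n_v\leq2\ell_a$. In the other cases the condition $U\subset F$ says that two extremal vectors lie in $F$, and we use (\ref{kappa}).

We check the hypotheses of Proposition \ref{quotient} for $S=Y$. Let $\gamma\in F_y$ lie in $H_0$, or be extremal in a constituent of $H_a$. The conditions $U\subset F$ and $\gamma\in F$ have codimension at most $3\ell_a$ in $D_a$. Next let $\gamma\in F_y$ be extremal in a constituent at $v|b$, $b\neq a$, with $\kappa(M)\leq\kappa_v$. The same conditions then have codimension at most $2\ell_a+w_b$ in $D_{\{a,b\}}$. In both cases Lemmas \ref{disc} and \ref{ceresa}(iii) give $\gamma\in R$.

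By Lemma \ref{disc}, $a$ moves on some disc along which $U\subset F_t$. So $\fg_a$ acts trivially on $H^1(C_U)$. This is absurd, since $U\subset H^1(C_U)$.
\end{proof}

For $\#I\geq2$, let $U_I$ be the test space formed with all the active $v$ dividing elements of $I$, and set $C_I=C_{U_I}$. If $I\subset J$, then $U_I\subset U_J$, and $C_I$ is a quotient of $C_J$.

\begin{lemma}\label{tower}
If $I$ is closed and $\#I\geq2$, then $\fg_a$ acts nontrivially on $H^1(C_I)$ exactly when $a\in I$. Consequently every chain $I_0\subsetneq\dots\subsetneq I_k$ of closed sets has $k\leq2+\log g$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{quotient} to $U_I$ and $S=Y_I$. The space $U_I$ and the spaces in hypothesis (i) stay in $F_t$ on the whole germ of $S$. So (i) follows from Lemma \ref{ceresa}(ii), with $S'=S$. For $b\notin I$ we have $\rho(I\cup\{b\})-\rho(I)>w_b$, since $I$ is closed. So (ii) follows from Lemmas \ref{disc} and \ref{ceresa}(iii). Every $b\notin I$ moves on $S$, so $\fg_b$ acts trivially on $H^1(C_I)$. For $a\in I$, the algebra $\fg_a$ does not kill $U_I$.

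The curves $C_{I_2},\dots,C_{I_k}$ therefore form a tower of covers of degree at least two. Their genera lie between $2$ and $g$, and the Riemann--Hurwitz formula gives $g-1\geq2^{k-2}$.
\end{proof}

\begin{theorem}\label{weighted}
If the integers $w_a$ are $\varepsilon$-admissible, then $\dim Y\leq\sum_aw_a+\beta(g,\varepsilon)$, where
$$\beta(g,\varepsilon)=3\,(2+\log g)\max\bigl(78/\varepsilon,\ 24\log(2g)\bigr).$$
\end{theorem}

\begin{proof}
Every $J\subset A$ lies in a closed set $I$ with $e(I)\leq e(J)$: take a maximal minimizer of $e$ among the sets containing $J$. In particular there is a closed set $I_0$ with $e(I_0)\leq0$.

Suppose that a closed set $I_j\neq A$ has been defined. The family over the smooth locus of $Y_{I_j}$ has monodromy algebra $\bigoplus_{a\notin I_j}\fg_a$, and the $w_a$ are still admissible for it. Its function $e$ is $e'(J)=e(I_j\cup J)-e(I_j)$, which is positive on nonempty sets. By Lemma \ref{balanced}, this family has a balanced constituent $M$, at some $v|a$. Lemma \ref{step} gives a set $J\ni a$ with
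$$0<e'(J)\leq3\ell_a-w_a .$$
In particular $\varepsilon n_v<3\ell_a$. In cases 1, 2 and 3 we have $n_v\geq\ell_a^2/26$, where in case 1 we use that $M$ is balanced. So $\ell_a<78/\varepsilon$. In case 4 we have $\min(k,r-k)\geq r/24$, so $2g\geq\binom rk\geq2^{r/24}$. In case 5 we have $2g\geq2^{\ell_a-1}$. In every case
$$\ell_a\leq L:=\max\bigl(78/\varepsilon,\ 24\log(2g)\bigr).$$
Hence there is a closed set $I_{j+1}\supset I_j\cup J$ with $e(I_{j+1})\leq e(I_j)+3L$.

By Lemma \ref{tower} we reach $A$ after at most $2+\log g$ steps. Thus $\dim Y-\sum w_a=e(A)\leq\beta(g,\varepsilon)$.
\end{proof}

By (\ref{kappa}), the integers $\lceil n_a/2\rceil$ are $\frac12$-admissible. This proves Theorem \ref{T3}.

\section{Reduction modulo large primes}\label{S3}

Fix $g$ and $d$, and a sequence of curves $C_i$ of genus $g$, in characteristics $p_i\to\infty$, with $m(C_i)\geq d$. We assume one of the following.
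\begin{itemize}
\item[(I)] The Jacobian of each $C_i$ is isogenous to an abelian variety defined over $\overline\F_{p_i}$.
\item[(II)] All the $C_i$ have the same first slope $\lambda>0$, and in any given number field $p_i$ splits completely for large $i$.
\end{itemize}
We shall show that $d\leq\beta(g,\frac12)$ in case (I), and $d\leq\beta(g,\lambda)$ in case (II). We first put the $C_i$ in one family. Then we construct horizontal subspaces in their de Rham cohomology, and transfer them to characteristic zero.

\subsection{Spreading out}

The $C_i$ define points $z_i$ of the moduli scheme of curves with level $3$ structure over $\Z[1/3]$. Pass to an infinite subsequence whose Zariski closure $\mathcal Y$ is minimal. Then $\mathcal Y$ is integral and flat over $\Z$, and every infinite subsequence is dense in it. These properties persist if we replace $\mathcal Y$ by an integral scheme that is generically finite and dominant over it, and lift almost all of the $z_i$.

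So we may assume that $\mathcal Y$ is smooth and affine over $\mathcal O=\mathcal O_E[1/N]$, for a number field $E\subset\C$, with geometrically connected fibres and an $\mathcal O$-point. We may also assume that the family over $Y=\mathcal Y_\C$ is as in Section \ref{S1}. We enlarge $E$ and $N$ when needed.

Consider the projectors of $\mathrm{End}(H)$ onto the $\fg_a$ and the $\fg_v$ that are orthogonal for the trace form. For each constituent $M$ at $v$, consider also the projector of $H$ onto the isotypic component $H_M$ under $\fg_v$. They are all fixed by the Mumford--Tate group. So they are $E$-linear combinations of Hodge tensors, and the projector onto $\fg_a$ is itself a Hodge tensor.

The de Rham component of a Hodge tensor on an abelian variety over $\overline\Q$ is defined over $\overline\Q$, by Deligne \cite{De2}. It is fixed by the crystalline Frobenius $\varphi$ at almost all primes, by Ogus \cite{Og} and Blasius \cite{Bs}. Apply this at the $\mathcal O$-point. A horizontal section is determined by its value at one point, both on $Y$ and on the $p$-adic completions of $\mathcal Y$. It follows that our projectors act on the relative de Rham cohomology over $\mathcal Y$, respecting the connection $\nabla$ and the Hodge filtration $\Fil$. The projector onto $\fg_a$ commutes with $\varphi$ at all primes of $\mathcal O$. The others do so at the primes that split completely in $E$.

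We use the same letters for the resulting bundles on $\mathcal Y$. After enlarging $N$, we may assume that the primes of $\mathcal O$ are large compared with $g$. We may also assume that the $\fg_a$ and $\fg_v$ are Lie algebras of semisimple group schemes, with perfect Killing forms.

\subsection{Horizontal subspaces}

Fix $z=z_i$ and $p=p_i$ with $i$ large, and let $K$ be a separable closure of the residue field of $z$. A subspace of a fibre over $K$ is \emph{horizontal} if it is stable under $\nabla_\partial$ for every derivation $\partial$ of $K$.

In case (I), let $\fh$ be one of the $\fg_a$, and set $\sigma=0$. In case (II), let $\fh$ be one of the active $\fg_v$, and let $\sigma$ be the sum of the positive Frobenius slopes of $\fh$ at $z$, counted with multiplicity. Let $n$ be the rank of $\fh/\Fil^0$, so that $n=n_a$ or $n=n_v$. The next argument is suggested by the semi-module stratification of de Jong and Oort \cite{JO}.

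\begin{proposition}\label{borel}
There is a horizontal Borel subalgebra $\fb\subset\fh_K$ such that
$$\dim\fb/(\fb\cap\Fil^0)\leq(n+\sigma)/2 .$$
\end{proposition}

\begin{proof}
Let $W_K$ be a Cohen ring of $K$ with a Frobenius lift, embedded compatibly in $W=W(\overline K)$. Set $L=W_K[1/p]$ and $L_0=W(\overline\F_p)[1/p]$. Since $\bigcap K^{p^j}=\overline\F_p$, the field of constants of $L$ is $L_0$. Lift the $K$-point of $\mathcal Y$ to $W_K$, and let $\fm$ be the fibre of $\fh$ at this lift. It is a $\nabla$-stable lattice in the $F$-isocrystal $\fh_L$.

There is a parabolic subalgebra $\fq\subset\fh_L$, stable under $\varphi$ and $\nabla$, with two properties. First, the slopes of its solvable radical $\fr$ add up to $-\sigma$. Second, $\fl=\fq/\fr$ is constant, which means that $\fl=\fl_0\otimes_{L_0}L$, where $\fl_0$ is the space of horizontal vectors. In case (I) we take $\fq=\fh_L$. The isogeny is defined over $K$, so the isocrystal of the Jacobian is constant, and so is the image of a horizontal projector. In case (II) we take the step of slopes $\leq0$ in the slope filtration. Then $\fl$ has slope zero, so it is constant because $K$ is separably closed \cite[Sections 3 and 4]{Ke}.

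The lattice $\fm\cap\fq$ is a parabolic subalgebra over $W_K$. Its image $\fm_\fl$ in $\fl$ is the Lie algebra of a semisimple group over this strictly henselian ring, so $\fl$ is split. The algebra $\fl_0$ is quasi-split by Steinberg's theorem. Since $L_0$ is algebraically closed in $L$, it is split too. An \emph{Iwahori lattice} in $\fl_0$ is the Lie algebra of an Iwahori group scheme of the adjoint group. These lattices are permuted by $\varphi$.

We compute lengths after extending scalars to $W$. Frobenius maps $H_W+p^{-1}\Fil^1H_W$ onto $H_W$. Passing to endomorphisms and applying the projector, we find
$$\varphi(\fm')=\fm,\qquad\text{where }\ \fm'=p^{-1}\Fil^1\fm+\Fil^0\fm+p\,\fm .$$
For lattices $P,Q$, let $l(P,Q)$ be the length of $P/(P\cap Q)$, and set $[P:Q]=l(P,Q)-l(Q,P)$. Choose an Iwahori lattice $\Lambda_0\subset\fl_0$ for which $l(\varphi\Lambda_0,\fm_\fl)$ is minimal. If $\fm'_\fl$ denotes the image of $\fm'\cap\fq$, then
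$$l(\Lambda_0,\fm'_\fl)=l(\varphi\Lambda_0,\fm_\fl)\leq l(\Lambda_0,\fm_\fl).$$

Let $\Lambda\subset\fq$ be the inverse image of $\Lambda_0\otimes W_K$, and let $\fb$ be the image of $\Lambda\cap\fm$ in $\fm/p\fm=\fh_K$. It is horizontal, because $\Lambda$ and $\fm$ are stable under $\nabla$. Over $W[1/p]$, the alcove of $\Lambda_0$ and the hyperspecial vertex of $\fm_\fl$ lie in a common apartment \cite{Ti}. With this vertex as origin, the image of $\Lambda_0\cap\fm_\fl$ modulo $p\fm_\fl$ is spanned by the Cartan subalgebra and the root spaces whose roots are positive on the alcove. So $\fb$ is a Borel subalgebra.

Set $\tau=l(\Lambda\cap\fm,\Lambda\cap\fm')$ and $\tau'=l(\Lambda\cap\fm',\Lambda\cap\fm)$. Since $\fm\cap\fm'=\Fil^0\fm+p\fm$, we have $\tau=\dim\fb/(\fb\cap\Fil^0)$. The index is additive in exact sequences, so
\begin{align*}
\tau-\tau'&=[\fr\cap\fm:\fr\cap\fm']+[\Lambda_0\cap\fm_\fl:\Lambda_0\cap\fm'_\fl]\\
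&=\sigma+l(\Lambda_0,\fm'_\fl)-l(\Lambda_0,\fm_\fl)\ \leq\ \sigma .
\end{align*}

The Killing form induces a perfect pairing, with values in $p^{-1}W/W$, between the $n$-dimensional spaces $\fm/(\fm\cap\fm')$ and $\fm'/(\fm\cap\fm')$. It is integral on $(\Lambda\cap\fm)\times(\Lambda\cap\fm')$. Indeed, on $\fq$ it factors through the reductive quotient, which is the orthogonal sum of its centre and $\fl$. It is integral on $\Lambda_0$, which preserves a lattice in every representation, and the central components of our elements have integral eigenvalues. So the images of $\Lambda\cap\fm$ and $\Lambda\cap\fm'$ are orthogonal, and $\tau+\tau'\leq n$. Adding the two inequalities gives the result.
\end{proof}

\begin{lemma}\label{slopes}
In case (II), let $M$ be a constituent at $v$.
\begin{itemize}
\item[(i)] The space $\Fil^1H_{M,K}$ contains a horizontal line.
\item[(ii)] In cases 1, 2 and 3 of the table, $\sigma\leq(1-2\lambda)n_v$.
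\end{itemize}
\end{lemma}

\begin{proof}
The semilinear Frobenius of $H_{M,K}$ has kernel $\Fil^1$, so it is not zero. It is nilpotent since $\lambda>0$, and its values are horizontal vectors. Take a vector outside $\Fil^1$. Its last nonzero iterate spans the required line.

For (ii) we may assume $\lambda<1/2$. The slopes of $H_M$ lie in $[\lambda,1-\lambda]$. Over $W[1/p]$, the slope grading normalizes $\fg_v$. So it is the sum of an element $\xi\in\fg_v$ and an operator on the multiplicity space of $M$, and the slopes of $\fg_v$ are the eigenvalues of $\mathrm{ad}\,\xi$.

In cases 2 and 3, the eigenvalues of $\xi$ on $M$ are $\pm x_j$, with $\frac12-\lambda\geq x_1\geq\dots\geq x_\ell\geq0$. Then $\sigma$ is a linear form in the $x_j$ with nonnegative coefficients, whose value at $(\frac12,\dots,\frac12)$ is $n_v$. The bound follows.

In case 1, average the slopes over the multiplicity space. We get $x_1,\dots,x_r\in[\lambda,1-\lambda]$ whose differences are the slopes of $\fg_v$. The Newton and Hodge polygons of $H_M$ have the same endpoints, so $\sum x_j=s$, where $s=\dim(F_y\cap M)$. Let $k(x)$ be the number of $x_j>x$. By concavity,
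$$\sigma=\sum_{i<j}|x_i-x_j|=\int_\lambda^{1-\lambda}k(x)\bigl(r-k(x)\bigr)dx\leq\frac{(s-r\lambda)(r-s-r\lambda)}{1-2\lambda}.$$
The numerator equals $n_v-r^2\lambda(1-\lambda)$. It is at most $(1-2\lambda)^2n_v$, since $r^2\geq4n_v$.
\end{proof}

\subsection{The bounds}

\begin{proposition}\label{transfer}
We have $d\leq\beta(g,\frac12)$ in case (I), and $d\leq\beta(g,\lambda)$ in case (II).
\end{proposition}

\begin{proof}
For each $i$, take a subalgebra given by Proposition \ref{borel} in every $\fh$. In case (II), take also a line given by Lemma \ref{slopes} in every $H_M$. After passing to a subsequence, the numbers $\sigma$ do not depend on $i$. These subspaces define a point $b_i$ above $z_i$ in a product $\mathcal B\to\mathcal Y$ of Grassmann bundles. The connection defines an integrable horizontal subbundle $\mathcal T$ of $T_{\mathcal B/\mathcal O}$.

Passing to a subsequence again, we may assume that the closure $\mathcal X$ of the $b_i$ is integral. It dominates $\mathcal Y$. The derivations of $K$ span a space of tangent vectors to $\mathcal X$ at $b_i$, whose dimension is the transcendence degree of $K$, hence at least $d$. These vectors lie in $\mathcal T$, because our subspaces are horizontal. By semicontinuity, $T_{\mathcal X/\mathcal O}\cap\mathcal T$ has dimension at least $d$ at every point where $\mathcal X$ is smooth over $\mathcal O$.

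On a dense open subset of $\mathcal X_\C$, this intersection is an involutive subbundle. Take a leaf through a point above a very general $y\in Y$. It projects isomorphically onto a germ $Z\subset Y$ of dimension at least $d$, along which the subspaces are flat. The conditions in Proposition \ref{borel} and Lemma \ref{slopes}(i) on the position of the subspaces are closed, so they hold along $Z$.

For a Borel subalgebra $\fb$, the number $\dim\fb/(\fb\cap\Fil^0)$ is the dimension of the orbit of the Hodge filtration under the corresponding Borel subgroup. There are finitely many such orbits.

In case (I), the period map therefore sends $Z$ into a subvariety of $D_a$ of codimension at least $w_a=\lceil n_a/2\rceil$, for each $a$. These integers are $\frac12$-admissible.

In case (II), let $w_v$ be the codimension of the Zariski closure of the image of $Z$ in $D_v$, and let $w_a$ be the sum of the $w_v$ over the active $v|a$. Projecting the flat line of $H_M$ to a copy of $M$, we get a nonzero vector of $M$ that lies in $F_t$ along $Z$. The orbit closure of its line contains an extremal line, so $w_v\geq\kappa(M)$ by semicontinuity. Thus $w_v\geq\kappa_v$. In cases 4 and 5, using both $M$ and $\overline M$, we also get $w_v\geq n_v/2\geq\lambda n_v$. In the other cases $w_v\geq(n_v-\sigma)/2\geq\lambda n_v$, by Lemma \ref{slopes}(ii). So the $w_a$ are $\lambda$-admissible.

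Let $\varepsilon$ be $\frac12$ or $\lambda$ accordingly. Let $S$ be the Zariski closure of $Z$, with monodromy algebra $\bigoplus_{a\in A'}\fg_a$. Theorem \ref{AS}, and Theorem \ref{weighted} for the family over the smooth locus of $S$, give
$$d+\sum_{a\in A'}w_a\leq\dim S\leq\sum_{a\in A'}w_a+\beta(g,\varepsilon),$$
and the result follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Suppose that, for infinitely many primes, some curve as in Theorem \ref{T1} has $m(C)>\beta(g,\frac12)$. This contradicts case (I) of Proposition \ref{transfer}. Since $\beta(g,\frac12)=O((\log g)^2)$, the first assertion of Theorem \ref{T1} follows. A supersingular abelian variety is isogenous to a power of an elliptic curve over $\overline\F_p$ \cite{LO}. So we can apply the first assertion at the generic points of the supersingular locus.

For Theorem \ref{T2}, let $E_1\subset E_2\subset\cdots$ be number fields with union $\overline\Q$. Suppose that for each $i$ there is a prime $p_i>i$, completely split in $E_i$, and a curve in characteristic $p_i$ with first slope $\lambda_i>0$ and more than $\beta(g,\lambda_i)$ moduli. There are finitely many Newton polygons in genus $g$, so we may assume that $\lambda_i$ is constant. This contradicts case (II). Hence one of the $E_i$ has the required property, since $\beta(g,\lambda)=O(\log g\,(\log g+1/\lambda))$.
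\end{proof}

Supersingular curves of compact type behave quite differently, and most of those obtained by clutching cannot be smoothed within the supersingular locus.

\begin{corollary}
Let $g=2h$ be large, and let $p$ be large in terms of $g$. A general chain of $h$ supersingular curves of genus two in characteristic $p$ is not a specialization of a smooth supersingular curve.
\end{corollary}

\begin{proof}
Supersingular curves of genus two have one modulus \cite{LO}, so every component of the locus of these chains has dimension at least $h$. For large $g$ this exceeds the bound of Theorem \ref{T1}.
\end{proof}

\end{document}
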